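# Uniqueness and orbital stability of energy-minimising solitary water waves with weak surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Bond number $0<\beta<1/3$, the two-dimensional water-wave energy has minimisers at every small fixed momentum, and the set of minimisers is conditionally stable. Their uniqueness has been open, because the phase of the carrier wave is undetermined at every order of perturbation theory. We prove that the minimiser is unique up to translation, symmetric and conditionally orbitally stable, for every $\beta$ outside a possibly empty set that can accumulate only at $0$. The proof gives the exponentially small gap between the actions of the elevation and depression waves.

## 1. Introduction

### 1.1 The problem and previous results

An irrotational perfect fluid occupies $\{0<y<1+\eta(x,t)\}$, with unit gravity and density and with surface tension $\beta$. Let $\psi$ be the velocity potential on the surface and $G(\eta)$ the Dirichlet–Neumann operator. Put
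$$\mathcal K(\eta)=\int \tfrac12\eta^2+\beta\big(\sqrt{1+\eta_x^2}-1\big),\qquad \mathcal L(\eta)=\tfrac12\int\eta_xG(\eta)^{-1}\eta_x .$$
The energy $\mathcal H=\frac12\int\psi G(\eta)\psi+\mathcal K$ and the momentum $\mathcal I=\int\psi\eta_x$ are conserved. A solitary wave of speed $\nu>0$ is a nonzero critical point $\eta\in H^2(\mathbb R)$ of the *action* $\mathcal K-\nu^2\mathcal L$, with $\psi=\nu G(\eta)^{-1}\eta_x$. For such a wave,
$$\mathcal I=2\mu,\qquad \mu=\nu\mathcal L,\qquad \mathcal H=(\mathcal K-\nu^2\mathcal L)+2\nu\mu. \tag{1}$$

Throughout, $0<\beta<1/3$. The squared phase speed $c^2(\xi)=(1+\beta\xi^2)\tanh(\xi)/\xi$ then attains its minimum $\nu_0^2$ at $\pm k$, where $k>0$. We parametrise speeds just below $\nu_0$ by
$$\nu(\varepsilon)^2=\nu_0^2-\tfrac12k^2(c^2)''(k)\,\varepsilon^2 .$$
For small $\varepsilon$ there are two even solitary waves, a depression wave $\eta^+_\varepsilon$ and an elevation wave $\eta_\varepsilon^-$, close to $\mp C\varepsilon\operatorname{sech}(\varepsilon kx)\cos kx$. This is due to Iooss, Kirchgässner and Pérouème [12]; we reconstruct the waves in §4. There are also infinitely many multi-packet waves [5].

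The best known stability result is due to Groves and Wahlén, completing work of Buffoni [4]. Below, $H_\star^{1/2}$ has squared norm $\int\xi^2\langle\xi\rangle^{-1}|\hat\psi|^2$.

**Theorem A** ([10, Theorems 1.4–1.6], with zero vorticity). *Fix a sufficiently small $M>0$. For small $\mu>0$, let $D_\mu$ be the set of minimisers of $\mathcal H$ subject to $\mathcal I=2\mu$, $\|\eta\|_{H^2}<M$, $\psi\in H^{1/2}_\star$.*

1. *$D_\mu$ is nonempty. It consists of solitary waves whose speeds satisfy $\nu_0-\nu\asymp\mu^2$ uniformly.*
2. *Fix $0\le r<2$ and $M'<M$, and measure distance in $H^r\times H_\star^{1/2}$. For every $\delta_1>0$ there is $\delta_2>0$ such that a solution starting within $\delta_2$ of $D_\mu$ stays within $\delta_1$ of $D_\mu$, as long as it exists, conserves $\mathcal H$ and $\mathcal I$, and satisfies $\|\eta\|_{H^2}\le M'$.*

This is stability of a set. Its elements are known to resemble wave packets with carrier $\cos(kx+\theta)$, but nothing is known about $\theta$. So Theorem A does not exclude a drift from a depression wave to an elevation wave. Groves and Wahlén point out that uniqueness of the minimiser would give orbital stability [10, §1.4]. The uncontrolled phase is also noted in [3]. For strong surface tension there is no carrier phase, and stability of individual waves is known [13], also in three dimensions [11].

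For the fifth-order KdV model, formal exponential asymptotics predict that only the two symmetric phases occur and that the depression wave is stable [15, 6]. The corresponding splitting problem for finite-dimensional analytic Hamiltonian systems is studied in [7, 8, 2]. Those results do not cover water waves, for which centre-manifold reduction provides only finite smoothness.

### 1.2 New results

In §3 we construct a real-analytic function $\Theta:(0,1/3)\to\mathbb R$ and prove that it has a **positive limit as $\beta\uparrow1/3$**. Its zeros, if there are any, can therefore accumulate only at $0$.

**Theorem 1.** *Suppose $\Theta(\beta)\ne0$ and fix a sufficiently small $M$. For all small $\mu>0$, the set $D_\mu$ consists of the translates of a single even solitary wave. It is a depression wave $\eta^+_\varepsilon$ if $\Theta(\beta)>0$, in particular for all $\beta$ near $1/3$, and an elevation wave $\eta^-_\varepsilon$ if $\Theta(\beta)<0$. This wave is orbitally stable in the sense of Theorem A(2).*

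**Theorem 2.** *Let $d_\pm(\varepsilon)$ be the action of $\eta_\varepsilon^\pm$.*

1. *For every $\beta\in(0,1/3)$,*
$$d_-(\varepsilon)-d_+(\varepsilon)=8\pi k^{11}\big(\Theta(\beta)+o(1)\big)e^{-\pi/(2\varepsilon)}\qquad(\varepsilon\to0).$$
2. *Suppose $\Theta(\beta)\neq0$ and $b<2$. There is $\delta>0$ such that, for small $\varepsilon$, every solitary wave of speed $\nu(\varepsilon)$ with $\|\eta\|_{H^2}<\delta$ and momentum at most $b$ times that of $\eta_\varepsilon^+$ is a translate of $\eta^+_\varepsilon$ or $\eta^-_\varepsilon$.*

Part 2 rules out small asymmetric single-packet waves. We do not determine whether $\Theta$ has zeros, and we do not treat infinite depth.

### 1.3 Method

We start from the idea of Naumkin and Raphaël [14] for fractional NLS travelling waves. One recentres the Fourier variable at the minimum of the travelling-wave symbol, rescales to a local NLS equation, and deduces uniqueness of minimisers from nondegeneracy of the NLS soliton. This uses an exact phase symmetry, which water waves lack.

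We therefore apply the idea to an envelope system that has this symmetry, with each harmonic truncated at distance $2/3$ from its centre. This yields a circle of approximate solutions with error $O(q^{2/3})$, where $q=e^{-\pi/(2\varepsilon)}$. Along the circle the action varies at order $q$, which exceeds the square of the error. That variation selects the phase.

Factoring out the exponential decay on the Fourier side is borrowed from the formal method of [15]. Using analytic dependence of a Stokes constant to obtain generic nonvanishing is a familiar device; see [7].

We write $u(x)=\int\hat u(\xi)e^{ix\xi}d\xi$ and $D=-i\partial_x$.

## 2. Normalisation

### 2.1 Conformal variables

We use Babenko's formulation [1, 4]. Let $f(\xi)=\xi\coth\xi$ and $K=f(D)$. For small $Y\in H^2$ put $X(\alpha)=\alpha+\int_0^\alpha KY$. There is a holomorphic function $Z$ on the unit strip that is real on the lower side, equals $X+i(1+Y)$ on the upper side, and has $\operatorname{Re}Z'\ge1/2$. It maps the strip conformally onto the fluid domain with profile $\eta=Y\circ X^{-1}$, and $\|\eta\|_{H^2}\asymp\|Y\|_{H^2}$.

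Every small $\eta$ arises in this way. Indeed, $Y\mapsto\eta\circ X$ is a weakly continuous self-map of a small closed ball in $H^2$, so it has a fixed point.

A change of variable and conformal invariance of the Dirichlet integral give
$$\mathcal K=\int\tfrac12Y^2(1+KY)+\beta\Big(\sqrt{(1+KY)^2+Y'^2}-1-KY\Big),\qquad\mathcal L=\tfrac12\int YKY .$$

Critical points in the two variables correspond. Let $p\circ X^{-1}\in L^2$ be the gradient of the action with respect to $\eta$. The variation with respect to $Y$ is $\int p\,(X'\delta Y-Y'\delta X)$, and $\int pY'=0$ by translation invariance. Thus $p=0$ makes $Y$ critical. Conversely, if $Y$ is critical, then $(pX')'=-K(pY')$. So $p\overline{Z'}$ is the upper trace of a Hardy-class function that is real on the lower side. Its product with $Z'$ is real on both sides and hence vanishes, giving $p=0$.

### 2.2 Scaling

Write $f(\xi)=\varphi(\xi^2)$, where $\varphi(z)=1+\sum_{j\ge1}2z/(z+j^2\pi^2)$ is strictly concave. The line $(1+\beta z)/\nu_0^2$ is tangent to $\varphi$ at $k^2$, so
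$$\nu_0^{-2}=\varphi(k^2)-k^2\varphi'(k^2),\qquad\beta=\nu_0^2\varphi'(k^2).$$
Hence $k\mapsto\beta$ is a decreasing analytic diffeomorphism from $(0,\infty)$ onto $(0,1/3)$. With $\lambda(\xi)=f(k\xi)$,
$$m_0(\xi):=\frac{1+\beta k^2\xi^2-\nu_0^2\lambda(\xi)}{k^4}=(\xi^2-1)^2\sum_{j\ge1}\frac{2\nu_0^2j^2\pi^2}{(k^2+j^2\pi^2)^2(k^2\xi^2+j^2\pi^2)}. \tag{2}$$
Put $m_*=\frac12m_0''(1)$ and $m_\varepsilon=m_0+m_*\varepsilon^2\lambda/\lambda(1)$.

Substitute $Y(\alpha)=-k^4u(k\alpha)$. The action at speed $\nu(\varepsilon)$ becomes $k^{11}J_\varepsilon(u)$, where
$$J_\varepsilon(u)=\int\ell(u),\qquad \ell(u)=\tfrac12u\,m_\varepsilon(D)u-F(\mathbf du),\qquad\mathbf du=(u,\lambda(D)u,ku').$$
Here $F(z)=k^{-12}\tilde F(k^4z)$ and
$$\tilde F(z)=\tfrac12z_1^2z_2-\beta\Big(\sqrt{(1-z_2)^2+z_3^2}-1+z_2-\tfrac12z_3^2\Big).$$
The function $F$ is even in $z_3$, is jointly analytic in $z$ and $k$ (including $k=0$), and satisfies
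$$F=\tfrac12z_1^2z_2-\tfrac\beta2z_2z_3^2+\beta k^4\big(\tfrac18z_3^4-\tfrac12z_2^2z_3^2\big)+O(|z|^5).$$
With $F_i=\partial_{z_i}F$, the solitary-wave equation is
$$m_\varepsilon(D)u=N(u):=F_1(\mathbf du)+\lambda(D)F_2(\mathbf du)-k\partial_xF_3(\mathbf du), \tag{3}$$
and $\mu=\frac12\nu k^7\int u\,\lambda(D)u$.

These definitions make sense at $k=0$, where $F(\mathbf du)=\frac12u^3$ and $N(u)=\frac32u^2$. Uniformly for bounded $k\ge0$ and $0\le\varepsilon\le1$,
$$c\big(\varepsilon^2+(|\xi|-1)^2\big)\le m_\varepsilon(\xi)\le C\langle\xi\rangle^4,\qquad1\le\lambda(\xi)\le C\langle\xi\rangle. \tag{4}$$

### 2.3 The NLS limit

Write $\lambda_j=\lambda(j)$. Take $\varepsilon=0$ and $u=2A\cos x+u_0+2u_2\cos2x$, with constants $u_0,u_2=O(A^2)$. To fourth order the mean of $\ell(u)$ is
$$\tfrac12m_0(0)u_0^2+m_0(2)u_2^2-A^2(b_0u_0+b_2u_2)+\beta k^6(\lambda_1^2-\tfrac34k^2)A^4,$$
where $b_0=2\lambda_1+1-\beta k^2$ and $b_2=2\lambda_1+\lambda_2+\beta k^2(\lambda_2-4\lambda_1)$. After eliminating $u_0$ and $u_2$, the cubic part of the first harmonic of $N$ is $m_*\gamma A^3$, with
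$$m_*\gamma=\frac{b_0^2}{m_0(0)}+\frac{b_2^2}{2m_0(2)}-2\beta k^6(\lambda_1^2-\tfrac34k^2). \tag{5}$$

We have $\gamma>0$ for all $k\ge0$. This is clear at $k=0$. For $k>0$, the inequality $kf'(k)<f(k)$ gives $\beta k^2<1$, and $k^4m_0(0)=1-\nu_0^2<1$. So the first term of (5) exceeds $4\lambda_1^2k^4>2\beta k^6\lambda_1^2$.

Put $a_*=\sqrt{2/\gamma}$ and $A_0=a_*\operatorname{sech}$. We use two elementary facts.

- The nonzero $H^1$ solutions of $-A''+A=\gamma|A|^2A$ form the orbit $\mathcal O=\{e^{i\theta}A_0(\cdot-y)\}$.
- The $L^2$ kernel of $-\partial^2+1-j(j+1)\operatorname{sech}^2$ is spanned by $\operatorname{sech}$ for $j=1$, and by $\operatorname{sech}'$ for $j=2$.

## 3. The envelope system and the constant $\Theta$

For $\varepsilon>0$ let $E(\kappa)=e^{-\pi|\kappa|/(2\varepsilon)}$ and $g\star h=E^{-1}\big((Eg)*(Eh)\big)$. Explicitly,
$$(g\star h)(\kappa)=\int g(t)h(\kappa-t)e^{-\pi d/\varepsilon}dt,$$
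where $d$ is the distance from $t$ to the segment joining $0$ and $\kappa$. For $\varepsilon=0$, define $\star$ by integrating over that segment only, and consider functions on $\kappa\ne0$.

For sequences $W=(W_n(\kappa))_{n\in\mathbb Z}$ put $(W\star V)_n=\sum_lW_l\star V_{n-l}$. Define $\mathbf dW$, $N(W)$ and $\ell(W)$ by replacing products with $\star$ in the power series, and $D$ with multiplication by $n+\kappa$. For $\varepsilon>0$ and every $\theta$, the map
$$\mathcal E_\theta W=\sum_ne^{in\theta}\int E(\kappa)W_n(\kappa)e^{i(n+\kappa)x}d\kappa$$
carries these operations to the original ones.

Let $\chi$ be the indicator function of $[-\frac23,\frac23]$. The *envelope system* is
$$m_\varepsilon(n+\kappa)W_n(\kappa)=\chi(\kappa)N(W)_n(\kappa),\qquad n\in\mathbb Z. \tag{6}$$
The Fourier transform of $\varepsilon A_0(\varepsilon x)$ is $Ea^0$, where $a^0=a_*/(1+e^{-\pi|\kappa|/\varepsilon})$. For $\varepsilon=0$ set $a^0=a_*$.

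**Proposition 3.** *Given $k_1$, there is $R$ such that, for $0\le k\le k_1$ and $0\le\varepsilon\le1/(10R)$, system (6) has a real solution with $W_{-n}(-\kappa)=W_n(\kappa)$ and the following properties.*

*(a) It satisfies*
$$|W_n|+|F(\mathbf dW)_n|+|\nabla F(\mathbf dW)_n|\le Ce^{-|n|+4R|\kappa|},\qquad|W_1-a^0|\le C(\varepsilon+|\kappa|)e^{4R|\kappa|}.$$

*(b) The number $\vartheta(k,\varepsilon):=-\ell(W)_{-1}(1)$ is continuous at every point $(k,0)$. The function $\vartheta(k,0)$ is independent of $k_1$ and real-analytic for $k>0$.*

*(c) $\vartheta(0,0)>0$.*

We define $\Theta(\beta)=\vartheta(k(\beta),0)$. Parts (b) and (c) give the properties stated in §1.2.

### 3.1 Two estimates

Assume $R\ge1$ and $R\varepsilon\le1/10$. Until $R$ is fixed in Step 3 below, constants are independent of $R$, $\varepsilon$ and $k\le k_1$. Put
$$\sigma=\varepsilon+|\kappa|,\qquad\rho=\frac\sigma{1+R|\kappa|},\qquad w_j=\frac{\rho^je^{4R|\kappa|}}{(1+R|\kappa|)^2}.$$
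Let $\mathcal X_j$ be the space with norm $\|g\|_j=\sup|g|/w_j$. The function $\rho$ is nondecreasing in $|\kappa|$, and $\varepsilon\le\rho\le\min(\sigma,1/R)$. For $j\le2$,
$$w_j=\sigma^j\phi_j(R|\kappa|),\quad\text{where }\phi_j(s)=e^{4s}(1+s)^{-2-j}\text{ is nondecreasing.} \tag{7}$$

**Lemma 4.** *For fixed nonnegative integers $i,i',j,j'$,*
$$(\sigma^iw_j)\star(\sigma^{i'}w_{j'})\le C\sigma^{i+i'}w_{j+j'+1}.$$

*Proof.* Let $\kappa\ge0$. On the segment $[0,\kappa]$, use the monotonicity of $\sigma$ and $\rho$, together with
$$\int_0^\kappa\frac{dt}{(1+Rt)^2(1+R(\kappa-t))^2}\le\frac{8\kappa}{(1+R\kappa)^3}.$$
Off the segment, the two arguments have moduli $d$ and $\kappa+d$. The integrand is at most
$$(\sigma^{i+i'}w_{j+j'})(\kappa)\,(1+d/\varepsilon)^Ce^{8Rd-\pi d/\varepsilon}.$$
Integration in $d$ gives a factor $C\varepsilon\le C\rho$. ∎

In particular,
$$w_0^{\star l}\le C^lR^{1+j-l}w_j\qquad\text{for }0\le j\le\min(4,l-1). \tag{8}$$

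Let $p=\frac\gamma2a^0\star a^0=|\kappa|/(1-e^{-\pi|\kappa|/\varepsilon})$, which equals $|\kappa|$ when $\varepsilon=0$. Then $0\le p\le\sigma$. Define
$$P_jh=\frac{j(j+1)}{\kappa^2+\varepsilon^2}\,p\star h .$$

**Lemma 5.** *The operator $I-P_1$ has a uniformly bounded inverse on the odd functions in $\mathcal X_1$. The same holds for $I-P_2$ on the even functions in $\mathcal X_2$.*

*Proof.* On the segment use (7) and $\int_0^\kappa(\kappa-t)(\varepsilon+t)^jdt\le\sigma^{j+2}/((j+1)(j+2))$. Off it, argue as in Lemma 4. This gives, for a suitable $C_0\ge3$,
$$P_jw_j\le\frac{\sigma^2}{\kappa^2+\varepsilon^2}\Big(\frac j{j+2}+\frac{C\varepsilon}\sigma\Big)w_j\le\tfrac34w_j\qquad\text{for }|\kappa|\ge C_0\varepsilon. \tag{9}$$
For $\varepsilon=0$ a Neumann series finishes the proof.

Let $\varepsilon>0$ and $\zeta=\kappa/\varepsilon$. In this variable $E(I-P_j)E^{-1}$ is the Fourier transform of $I-j(j+1)(1-\partial^2)^{-1}\operatorname{sech}^2$. By §2.3 and the Fredholm alternative, it is invertible on $L^2$ functions of the stated parity.

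If $\|g\|_j=1$, then $|Eg|\le\varepsilon^j(1+|\zeta|)^je^{-|\zeta|}$. So $h=g+P_jh$ has a unique solution of that parity with $Eh\in L^2(d\zeta)$, and its norm is at most $C\varepsilon^j$. Cauchy–Schwarz in the equation gives $|Eh|\le C\varepsilon^j$ everywhere. Hence $|h|\le Cw_j$ for $|\zeta|\le C_0$.

For $|\zeta|\ge C_0$ we have (9), and also $P_jE^{-1}=j(j+1)(1+\zeta^2)^{-1}E^{-1}\le\frac34E^{-1}$. Therefore, for $t>0$, the finite number $S_t=\sup|h|/(w_j+tE^{-1})$ satisfies $S_t\le\max(C,1+\frac34S_t)$. Letting $t\to0$ gives $\|h\|_j\le C$. ∎

### 3.2 Proof of Proposition 3

**Step 1: elimination of the harmonics $n\ne\pm1$.** Given $a\in\mathcal X_0$, put $\check a(\kappa)=a(-\kappa)$, $W_1=\chi a$ and $W_{-1}=\chi\check a$. Solve the equations (6) with $n\ne\pm1$ recursively as a power series $W=\sum_{l\ge1}W^{(l)}$ in $a$. Each $W_n^{(l)}$ is an $l$-fold $\star$-product of factors $a,\check a$, with a bounded kernel inserted under the integral. It vanishes unless $|n|\le l$ and $n\equiv l\pmod 2$. Let $c_{l,n}$ be the supremum of the modulus of its kernel.

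On the support of $\chi$, the multipliers in $\mathbf d$ and the outer multipliers in $N$ are $O(\langle n\rangle)$. By (4), $1/m_\varepsilon=O(\langle n\rangle^{-2})$ there for $n\neq\pm1$. So $\sum_{l,n}\langle n\rangle c_{l,n}t^l$ is majorised by the analytic solution $y(t)$, $y(0)=0$, of
$$y=Ct+\sum_{j\ge2}(Cy)^j .$$
Hence the degree-$l$ kernels of $W$, $F(\mathbf dW)$ and $\nabla F(\mathbf dW)$ are bounded by $C^l$. By (8), when $\|a\|_0\le a_*+1$ and $R$ is large, all these series converge geometrically and obey the first bound in (a).

Since $F$ is even in $z_3$, the construction preserves reality and the symmetry $(n,\kappa)\mapsto(-n,-\kappa)$. It remains to solve the equation with $n=1$:
$$a=\frac{\chi N(W)_1}{m_\varepsilon(1+\kappa)}=\sum_{l=3,5,\dots}\mathcal G^{(l)}(a). \tag{10}$$
Any solution automatically satisfies $a=\chi a$. Since $m_\varepsilon(1+\kappa)\ge c\sigma^2$ on the support of $\chi$, (8) shows that for $l\ge5$ the $l$-linear map $\mathcal G^{(l)}:\mathcal X_0^l\to\mathcal X_2$ has norm at most $C^lR^{5-l}$.

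**Step 2: the cubic term.** The term $\mathcal G^{(3)}(a)$ is $(\kappa^2+\varepsilon^2)^{-1}a\star a\star\check a$ with a bounded kernel $T(\kappa_1,\kappa_2,\kappa_3)$ inserted. With $s=\sum\sigma(\kappa_i)$, we claim that
$$T=\gamma+T_1+T_2,\qquad|T_1|\le Cs,\qquad|T_2|\le Cs^2, \tag{11}$$
where $T_1$ is odd under the simultaneous change of sign of the $\kappa_i$.

Consider bounded functions whose odd part is $O(s)$ and whose even part is an $\varepsilon$-independent constant plus $O(s^2)$. They form an algebra. This algebra contains every bounded function that is smooth in $(\kappa_1,\kappa_2,\kappa_3,\varepsilon^2)$ near the origin. It also contains $\chi(\kappa)(\kappa^2+\varepsilon^2)/m_\varepsilon(1+\kappa)$, because
$$m_\varepsilon(1+\kappa)=m_*(\kappa^2+\varepsilon^2)+c_1\kappa^3+c_2\varepsilon^2\kappa+O(\sigma^4).$$
The kernel $T$ is a finite sum of products of such factors. Its constant is $\gamma$ by (5). This proves (11).

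Split $\mathcal G^{(3)}=\mathcal G_0+\mathcal G_1+\mathcal G_2$ according to (11). By Lemma 4 and $\rho\le\sigma$, the trilinear maps
$$\mathcal G_i:\mathcal X_{j_1}\times\mathcal X_{j_2}\times\mathcal X_{j_3}\to\mathcal X_{j_1+j_2+j_3+i} \tag{12}$$
are uniformly bounded.

**Step 3: contraction.** We have $\mathcal G_0(a^0)=a^0$. This is the NLS equation if $\varepsilon>0$, and the identity $\gamma a_*^2=2$ if $\varepsilon=0$. The derivative $P$ of $\mathcal G_0$ at $a^0$ equals $P_1$ on odd functions and $P_2$ on even functions. With $a=a^0+h$, equation (10) becomes
$$h=(I-P)^{-1}\big(\mathcal G_1(a^0)+\mathcal R(h)\big). \tag{13}$$
Here $\mathcal G_1(a^0)$ is **odd** and bounded in $\mathcal X_1$. The remainder $\mathcal R$ consists of:

- the terms of $\mathcal G_0$ containing $h$ at least twice;
- the terms of $\mathcal G_1$ containing $h$ at least once;
- all of $\mathcal G_2$, and all $\mathcal G^{(l)}$ with $l\ge5$.

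By (12) and Step 1, $\mathcal R$ is bounded and Lipschitz from any fixed ball of $\mathcal X_1$ into $\mathcal X_2$, uniformly for large $R$.

Use the norm $\|h\|_*=\|h^{\rm odd}\|_1+R^{-1/2}\|h^{\rm even}\|_2$. It satisfies $\|h\|_1\le\|h\|_*\le2R^{-1/2}\|h\|_2$. By Lemma 5, the right side of (13) is a contraction of a ball of fixed radius once $R$ is large. Fix such an $R$. This proves existence and (a).

By (7), $\|h\|_*$ decreases as $R$ increases. So the solution does not change when $R$ and the radius are enlarged. In particular it is independent of $k_1$.

**Step 4: continuity.** Let $(k_i,\varepsilon_i)\to(k,0)$. By dominated convergence, all the multilinear maps above preserve pointwise convergence on $\kappa\ne0$ for sequences bounded in $\mathcal X_0$.

The inverses in Lemma 5 preserve it for sequences bounded in $\mathcal X_j$. Indeed, let $g_i\to g$ in this sense, and let $h_i,h$ be the corresponding solutions. By the reverse Fatou lemma, $H=\limsup|h_i-h|$ satisfies $H\le P_jH$ and $H\le Cw_j$, with operator and weight taken at $\varepsilon=0$. Then (9) forces $H=0$.

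Thus every Picard iterate of (13) converges pointwise. The iteration converges uniformly in the parameters, so the fixed points converge pointwise too. Finally, $\vartheta$ is a uniformly convergent sum of multilinear integrals in $a$. Hence $\vartheta(k_i,\varepsilon_i)\to\vartheta(k,0)$.

**Step 5: analyticity.** Let $\varepsilon=0$, and let $k$ range over a small complex disc centred at a positive number. The terms of the sum in (2) have small arguments, so (4) holds for the moduli, up to constants. All kernels and $a_*$ are holomorphic in $k$, and $P$ is independent of $k$. Steps 1–3 apply to complex-valued functions and express $\vartheta(k,0)$ as a uniform limit of holomorphic functions. This proves (b).

**Step 6: positivity.** Let $k=\varepsilon=0$. Then (6) reads $m_0W=\frac32\chi\,W\star W$, so all kernels in Step 1 are nonnegative. The function $a=W_1$ is continuous for $0<|\kappa|\le\frac23$, and positive near $0$ by (a).

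Suppose it had a zero $\kappa_0$ of least modulus in this range. The right side of (10) at $\kappa_0$ involves only values on $|\kappa|<|\kappa_0|$, so it is strictly positive. This is a contradiction. Hence $W_{\pm1}>0$ on $(0,\frac23]$, and all $W_n\ge0$.

By (6),
$$\vartheta(0,0)=\sum_{n_1+n_2+n_3=-1}\ \int_{\substack{\kappa_1+\kappa_2+\kappa_3=1\\ \kappa_i\ge0}}\Big(\tfrac12-\tfrac34\chi(\kappa_1+\kappa_2)\Big)\prod_{i=1}^3W_{n_i}(\kappa_i)\,d\kappa_1d\kappa_2 .$$
On this simplex, $\chi(\kappa_1+\kappa_2)$ is the indicator of $\kappa_3\ge\frac13$. Symmetrising replaces the bracket by
$$\tfrac14\big(2-\#\{i:\kappa_i\ge\tfrac13\}\big),$$
which is nonnegative almost everywhere. The contribution of $(n_i)=(1,-1,-1)$ near $(\kappa_i)=(\frac12,\frac14,\frac14)$ is strictly positive. This proves (c). ∎

## 4. Reduction of the exact equation

From now on $k>0$ is fixed, and constants may depend on it. The reduction in this section is of a standard type [9]. To allow differentiation in the speed, we consider (3) with $m=m_{\tau\varepsilon}$, where $\frac12\le\tau\le2$. When $\tau$ is omitted, it equals $1$.

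Let $\Pi_+$ and $\Pi$ be the Fourier projections onto $|\xi-1|\le\frac14$ and $||\xi|-1|\le\frac14$. The *envelope* $A$ of a function $u$ is defined by $\Pi_+u=\varepsilon A(\varepsilon x)e^{ix}$. Put
$$|u|_s=\|\langle\xi\rangle^s\hat u\|_{L^1}+\varepsilon^{1/2}\|u\|_{H^{s+1}}\le C\|u\|_{H^{s+1}}.$$
Uniformly in $\varepsilon$, $|\cdot|_0$ is an algebra norm. Hence $N$ is analytic from a small $|\cdot|_1$-ball into the space with norm $|\cdot|_{-1}$. By (4), $(1-\Pi)m^{-1}$ is bounded in the opposite direction.

Consequently, for $u_1=\Pi u_1$ and $r$ in small fixed balls of these two norms, the equation
$$(1-\Pi)\big(J'(u_1+z)-r\big)=0$$
has a unique small solution $z=S(u_1,r)\in\ker\Pi$. It is analytic with uniform bounds, and $|S(u_1,0)|_1\le C|u_1|_1^2$.

Regard $H^1(\mathbb R;\mathbb C)$ as a real Hilbert space, and put $[A]=\|\hat A\|_{L^1}+\|A\|_{L^2}\le C\|A\|_{H^1}$. Whenever $\varepsilon[A]$ is small, define
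$$u_1=2\operatorname{Re}\Pi_+\big(\varepsilon A(\varepsilon x)e^{ix}\big),\qquad U(A)=u_1+S(u_1,0),$$
$$\mathcal F_{\varepsilon,\tau}(A)=A-\big(\text{envelope of }m^{-1}N(U(A))\big).$$
Small solutions of (3) correspond, through their envelopes, to zeros of $\mathcal F_{\varepsilon,\tau}$.

**Lemma 6.** *As a map into $H^1$, in the $C^2$ norm on bounded subsets of $H^1\times[\frac12,2]$,*
$$\mathcal F_{\varepsilon,\tau}(A)=\mathcal F_{0,\tau}(A)+O(\varepsilon),\qquad\mathcal F_{0,\tau}(A):=A-\gamma(\tau^2-\partial^2)^{-1}(|A|^2A).$$

*Proof.* Expand $A-\mathcal F_{\varepsilon,\tau}(A)$ in powers of $A$. The quadratic term vanishes, since the quadratic part of $N(u_1)$ has spectrum within $\frac12$ of $\{0,\pm2\}$.

Since $|u_1|_1\le C\varepsilon[A]$, the degree-$l$ part of $N(U(A))$ has $L^2$ norm at most $\varepsilon^{-1/2}(C\varepsilon[A])^l$. By (4), the corresponding envelope has $H^2$ norm at most
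$$C^l\varepsilon^{l-3}[A]^l. \tag{14}$$

As in (11), the cubic term has Fourier kernel
$$(\tau^2+\zeta^2)^{-1}\Big(\gamma+O\big(\varepsilon(1+\textstyle\sum|\zeta_i|)\big)\Big),\qquad\zeta=\zeta_1+\zeta_2+\zeta_3 .$$
Young's inequality bounds the error by $C\varepsilon\|A\|_{H^1}^3$. These multilinear estimates also control derivatives in $A$. They hold for derivatives in $\tau$ as well, because $|\partial_\tau^jm^{-1}|\le C_jm^{-1}$ and the kernel expansion can be differentiated in $\tau$. ∎

### The two even waves

Call $A$ *symmetric* if $\hat A$ is real. This corresponds to even $u$, and $\mathcal F_{\varepsilon,\tau}$ commutes with the reflection $A\mapsto\overline{A(-\cdot)}$.

By §2.3, $d\mathcal F_0(A_0)$ is a self-adjoint compact perturbation of the identity on $H^1$, with kernel $\mathcal N=\operatorname{span}_{\mathbb R}\{iA_0,A_0'\}$. Symmetric functions are orthogonal to $\mathcal N$. So for $\tau$ near $1$ and small $\varepsilon$, there is a unique symmetric zero of $\mathcal F_{\varepsilon,\tau}$ near $\pm A_0$. It equals $\pm\tau A_0(\tau\,\cdot)+O(\varepsilon)$ in $C^1$ with respect to $\tau$.

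Let $u^\pm_\varepsilon$ be the solutions obtained at $\tau=1$. Their profiles are the even waves $\eta_\varepsilon^\pm$, with $\eta_\varepsilon^+(0)<0<\eta_\varepsilon^-(0)$. By uniqueness, the solutions at nearby $\tau$ are $u^\pm_{\tau\varepsilon}$.

For $U(A)$ we have, in $C^1$ on bounded sets,
$$\mu=\nu_0k^7\lambda_1\varepsilon\big(\|A\|_{L^2}^2+O(\varepsilon)\big). \tag{15}$$
Let $\mu_\pm(\varepsilon)$ be the value of $\mu$ at $u_\varepsilon^\pm$. Differentiating in $\tau$, and using that $u_\varepsilon^\pm$ is a critical point, we get
$$\mu_\pm'(\varepsilon)\to2\nu_0k^7\lambda_1a_*^2>0,\qquad d_\pm'=-2\nu'\mu_\pm . \tag{16}$$

### Compactness

**Lemma 7.** *There is $\delta_0>0$ with the following property. Let $\varepsilon_i\to0$, and let $u_i\neq0$ solve (3) with $\|u_i\|_{H^2}\le\delta_0$ and $\|u_i\|^2_{L^2}=O(\varepsilon_i)$. Along a subsequence, either the envelopes satisfy $\operatorname{dist}_{H^1}(A_i,\mathcal O)\to0$, or both the momentum and the action of $u_i$ are at least $2-o(1)$ times the positive momentum and action of $u^+_{\varepsilon_i}$.*

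*Proof.* Since $\varepsilon_i[A_i]\le C\delta_0$, summing (14) gives
$$c[A_i]\le\|A_i\|_{H^2}\le C[A_i]^3 .$$
In particular $[A_i]\ge c$. The $A_i$ are bounded in $L^2$, and $\|\hat A\|_{L^1}\le C\|A\|_{L^2}^{3/4}\|A\|_{H^2}^{1/4}$. Hence $\|A_i\|_{H^2}\le C+C\|A_i\|_{H^2}^{3/4}$, so they are bounded in $H^2$.

By Lemma 6, $\mathcal F_0(A_i)\to0$. Together with the lower bound, this gives $\liminf\|A_i\|_\infty>0$. After translation, a subsequence converges weakly and locally uniformly to some $A_\infty\in\mathcal O$.

If the convergence is uniform, then $\mathcal F_0(A_i)\to0$ gives convergence in $H^1$. Otherwise a second, divergent sequence of translations gives another weak limit in $\mathcal O$. In that case $\liminf\|A_i\|^2\ge2\|A_0\|^2$ in both $L^2$ and $H^1$.

The conclusion now follows from (15) and the formula
$$J_\varepsilon(U(A))=\tfrac12m_*\varepsilon^3\big(\|A\|_{H^1}^2+O(\varepsilon)\big),$$
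valid for zeros $A$ of $\mathcal F_\varepsilon$ that are bounded in $H^2$. To prove it, note that the expansion in Lemma 6 gives
$$\frac d{dt}J_\varepsilon(U(tA))=t\langle mu_1,u_1\rangle-t^3Q+O(\varepsilon^4),$$
with $Q$ independent of $t$. This vanishes at $t=1$. Integrating over $[0,1]$ gives $J_\varepsilon(U(A))=\frac14\langle mu_1,u_1\rangle+O(\varepsilon^4)$, and expanding $m$ at $\pm1$ gives the formula. ∎

## 5. Selection of the phase

Recall that $q=e^{-\pi/(2\varepsilon)}$.

**Proposition 8.** *We have $J_\varepsilon(u_\varepsilon^-)-J_\varepsilon(u_\varepsilon^+)=8\pi(\Theta+o(1))q$. If $\Theta\ne0$, there is $\delta>0$ such that, for small $\varepsilon$, every zero of $\mathcal F_\varepsilon$ within $H^1$-distance $\delta$ of $\mathcal O$ corresponds to a translate of $u_\varepsilon^+$ or $u_\varepsilon^-$.*

*Proof.* Write $J=J_\varepsilon$. We write $O_*(t)$ for a quantity that is $O(\varepsilon^{-C}t)$ together with its first $\theta$-derivative.

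**Approximate solutions.** Take $W$ from Proposition 3 and put $v_\theta=\mathcal E_\theta W$. This function is real. It is $O(\varepsilon^{1/2})$ in $H^2$, as is each of its $\theta$-derivatives. By (6) and Proposition 3(a),
$$r_\theta:=J'(v_\theta)=\mathcal E_\theta\big[(\chi-1)N(W)\big]=O_*(q^{2/3})\quad\text{in }L^2. \tag{17}$$

The integrable function $\ell(v_\theta)$ has Fourier transform $\sum_ne^{in\theta}(E\,\ell(W)_n)(\xi-n)$. This is a uniformly convergent sum of convolutions of $L^2$ functions, so it is continuous and can be evaluated at $\xi=0$. Since $|\ell(W)_n(-n)|\le Ce^{4R|n|}$, we obtain
$$J(v_\theta)=2\pi\sum_ne^{in\theta}q^{|n|}\ell(W)_n(-n)=\text{const}-4\pi q\,\vartheta(k,\varepsilon)\cos\theta+O(q^2) \tag{18}$$
in $C^2$ with respect to $\theta$.

Only $n=1$ contributes to $\Pi_+v_\theta$, because $\frac23+\frac14<1$. So the envelope of $v_\theta$ is exactly $e^{i\theta}B$, with $B$ symmetric. By Proposition 3(a), $B=A_0+O(\varepsilon)$ in $H^1$. Moreover $v_\theta=\Pi v_\theta+S(\Pi v_\theta,r_\theta)$. Hence (17) gives
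$$U(e^{i\theta}B)-v_\theta=O_*(q^{2/3})\ \text{ in }H^2,\qquad\mathcal F_\varepsilon(e^{i\theta}B)=O_*(q^{2/3})\ \text{ in }H^1. \tag{19}$$

**Reduction to the circle.** Let $\mathsf P$ be the $H^1$-orthogonal projection onto $\mathcal N^\perp$. Consider the equation
$$\mathsf P\,e^{-i\theta}\mathcal F_\varepsilon\big(e^{i\theta}(B+h)\big)=0,\qquad h\in\mathcal N^\perp. \tag{20}$$
Its left side is $\mathsf P\mathcal F_0(A_0+h)+O(\varepsilon)$ in $C^2$. So it has a unique solution $h_\theta$ in a ball of fixed radius, and its linearisation is uniformly invertible there. Applying (19) to (20) and to its $\theta$-derivative gives $h_\theta=O_*(q^{2/3})$. Put
$$\tilde u_\theta=U\big(e^{i\theta}(B+h_\theta)\big)=v_\theta+z_\theta,\qquad z_\theta=O_*(q^{2/3})\ \text{ in }H^2 .$$

Every zero $A$ of $\mathcal F_\varepsilon$ near $\mathcal O$ corresponds to a translate of some $\tilde u_\theta$. Indeed, translating $u$ by $s$ replaces $A$ by $e^{is}A(\cdot+\varepsilon s)$. So we may assume that the nearest point of $\mathcal O$ is $e^{i\theta}A_0$. Then $e^{-i\theta}A-B$ is small, lies in $\mathcal N^\perp$ and solves (20).

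For $\theta\in\{0,\pi\}$, uniqueness makes $h_\theta$ symmetric, and then the projection in (20) can be dropped. Thus $\tilde u_0=u_\varepsilon^+$ and $\tilde u_\pi=u_\varepsilon^-$. By (17),
$$J(\tilde u_\theta)=J(v_\theta)+O(\varepsilon^{-C}q^{4/3}).$$
The first assertion follows from (18) and Proposition 3(b).

**The phase equation.** If $\tilde u_\theta$ solves (3), then $\Gamma(\theta):=\langle J'(\tilde u_\theta),\partial_\theta v_\theta\rangle$ vanishes. Since $J''(v_\theta)\partial_\theta v_\theta=\partial_\theta r_\theta$, Taylor's formula gives
$$\Gamma(\theta)=\partial_\theta J(v_\theta)+\langle z_\theta,\partial_\theta r_\theta\rangle+\int_0^1(1-t)\,J'''(v_\theta+tz_\theta)[z_\theta,z_\theta,\partial_\theta v_\theta]\,dt .$$
The derivatives of $J$ are uniformly bounded on a small ball in $H^2$, so the last two terms are $O_*(q^{4/3})$. If $\Theta\neq0$, then (18) yields
$$\frac{\Gamma(\theta)}{4\pi q\,\Theta}\to\sin\theta\quad\text{in }C^1(\mathbb R/2\pi\mathbb Z).$$
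So $\Gamma$ has exactly two zeros for small $\varepsilon$. We already know that $0$ and $\pi$ are zeros. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** Part 1 is the first assertion of Proposition 8, multiplied by $k^{11}$.

For part 2, choose $\delta$ so that $\|\eta\|_{H^2}<\delta$ implies $\|u\|_{H^2}\le\delta_0$. Suppose there are counterexamples $u_i$ with $\varepsilon_i\to0$. Since $\lambda\ge1$, the momentum bound gives $\|u_i\|_{L^2}^2=O(\varepsilon_i)$. It also excludes the second alternative in Lemma 7. So the envelopes approach $\mathcal O$ along a subsequence, and Proposition 8 gives a contradiction. ∎

**Proof of Theorem 1.** Choose $\varepsilon_0$ so that $\mu_\pm'>0$ on $(0,\varepsilon_0)$. For small $\mu$, define $\varepsilon_\pm$ by $\mu_\pm(\varepsilon_\pm)=\mu$. By (16), the function
$$e_\pm(t)=d_\pm(t)+2\mu\,\nu(t)$$
has derivative $2\nu'(t)(\mu-\mu_\pm(t))$. Since $\nu'<0$, it has a strict global minimum on $(0,\varepsilon_0)$ at $\varepsilon_\pm$. By (1), the minimum value is the energy of $\eta^\pm_{\varepsilon_\pm}$, which is an admissible competitor in Theorem A.

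Take any element of $D_\mu$. Let $\nu(\varepsilon)$ be its speed and $u$ its normalised conformal profile. By Theorem A, $\varepsilon\asymp\mu$, so $\|u\|_{L^2}^2=O(\varepsilon)$. For small $M$ we also have $\|u\|_{H^2}\le\delta_0$. By (1) and minimality, for both signs,
$$k^{11}J_\varepsilon(u)+2\mu\nu(\varepsilon)\le e_\pm(\varepsilon_\pm)\le e_\pm(\varepsilon)=k^{11}J_\varepsilon(u_\varepsilon^\pm)+2\mu\nu(\varepsilon). \tag{21}$$
Thus $J_\varepsilon(u)\le J_\varepsilon(u_\varepsilon^\pm)$. This excludes the second alternative in Lemma 7 along any sequence of minimisers with $\mu\to0$. So the envelopes of minimisers approach $\mathcal O$ uniformly.

By Proposition 8, for small $\mu$ the function $u$ is a translate of $u_\varepsilon^+$ or $u_\varepsilon^-$. By (21) it is the one with the smaller action, so its sign is the sign of $\Theta$. For that sign equality holds throughout (21), which forces $\varepsilon=\varepsilon_\pm$.

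The speed is therefore determined by $\mu$, and the profile is determined up to translation. They determine $\psi=\nu G(\eta)^{-1}\eta_x$. Since $D_\mu$ is nonempty and translation invariant, it is a single translation orbit. Theorem A(2) is then the orbital stability of this wave. ∎

## References

1. K. I. Babenko, Some remarks on the theory of surface waves of finite amplitude, *Soviet Math. Dokl.* 35 (1987).
2. I. Baldomá, P. Martín, D. Scarcella, Chaotic phenomena in generic unfoldings of the Hamilton Hopf bifurcation with emphasis on the restricted planar circular 3-body problem beyond the Gascheau–Routh mass ratio, arXiv:2511.05333.
3. D. Breit, E. Wahlén, A variational approach to solitary gravity-capillary interfacial waves with infinite depth, arXiv:1607.01308.
4. B. Buffoni, Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation, *Arch. Ration. Mech. Anal.* 173 (2004); Conditional energetic stability of gravity solitary waves in the presence of weak surface tension, *Topol. Methods Nonlinear Anal.* 25 (2005).
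5. B. Buffoni, M. D. Groves, A multiplicity result for solitary gravity-capillary waves in deep water via critical-point theory, *Arch. Ration. Mech. Anal.* 146 (1999).
6. D. C. Calvo, T.-S. Yang, T. R. Akylas, On the stability of solitary waves with decaying oscillatory tails, *Proc. R. Soc. Lond. A* 456 (2000).
7. J. P. Gaivão, Analytic invariants for the 1:−1 resonance, arXiv:1105.1349.
8. J. P. Gaivão, V. Gelfreich, Splitting of separatrices for the Hamiltonian-Hopf bifurcation with the Swift–Hohenberg equation as an example, *Nonlinearity* 24 (2011).
9. M. D. Groves, An existence theory for gravity-capillary solitary water waves, *Water Waves* 3 (2021).
10. M. D. Groves, E. Wahlén, Existence and conditional energetic stability of solitary gravity-capillary water waves with constant vorticity, *Proc. Roy. Soc. Edinburgh A* 145 (2015); numbering as in arXiv:1307.0028. See also *C. R. Math.* 348 (2010), 397–402.
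11. C. Gui, S. Lai, Y. Liu, J. Wei, W. Yang, Stability of solitary capillary-gravity water waves in three dimensions, arXiv:2511.06629.
12. G. Iooss, K. Kirchgässner, Bifurcation d'ondes solitaires en présence d'une faible tension superficielle, *C. R. Acad. Sci. Paris* 311 (1990); G. Iooss, M.-C. Pérouème, Perturbed homoclinic solutions in reversible 1:1 resonance vector fields, *J. Differential Equations* 102 (1993).
13. A. Mielke, On the energetic stability of solitary water waves, *Philos. Trans. R. Soc. Lond. A* 360 (2002).
14. I. Naumkin, P. Raphaël, On small traveling waves to the mass critical fractional NLS, *Calc. Var. Partial Differential Equations* 57 (2018).
15. T.-S. Yang, T. R. Akylas, On asymmetric gravity-capillary solitary waves, *J. Fluid Mech.* 330 (1997).
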